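# Painlevé-I regularization and flutter for smooth vortex filaments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the binormal motion of a weakly curved vortex filament whose torsion decreases slowly along it. The initial profiles are only $C^\infty$ and range over an open set, and their scattering data are not modified. We prove that near its focal point the filament follows an explicit solution of the dispersionless Da Rios system, which ends in an elliptic umbilic catastrophe. At the catastrophe, curvature and torsion are given by the tritronquée solution of the Painlevé-I equation. Every pole of that solution produces a spike in which the curvature triples. This proves the conjecture of Konopelchenko and Ortenzi for such filaments when the squared initial curvature is large compared with the modulation parameter $\epsilon$ and at most $c\,\epsilon\log(1/\epsilon)$.

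## 1. Introduction

In the localized induction approximation a vortex filament $\vec C(s,t)$, parametrized by arclength, moves with velocity $\vec C_t=\vec C_s\wedge\vec C_{ss}$. Its curvature and torsion obey the Da Rios system [1]
$$K_t=-2K_s\tau-K\tau_s,\qquad \tau_t=KK_s-2\tau\tau_s+(K_{ss}/K)_s ,\tag{1}$$
and the Hasimoto function $\psi=K\exp(i\int\tau\,ds)$ solves the focusing NLS equation $i\psi_t+\psi_{ss}+\frac12|\psi|^2\psi=0$ [2]. If $K$ and $\tau$ depend on the slow variables $x=\epsilon s$, $y=\epsilon t$, the last term of (1) is formally small. Dropping it gives an elliptic equation for $\beta=-\tau+iK$,
$$\beta_y=\tfrac12(3\beta+\bar\beta)\beta_x .\tag{2}$$

Konopelchenko and Ortenzi [3] attributed the rapid oscillation, or flutter, of a filament to the elliptic umbilic gradient catastrophe of (2). By a formal argument they arrived at the Painlevé-I equation
$$\Omega_{\xi\xi}=6\Omega^2-\xi .$$
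Following Dubrovin, Grava and Klein [4], they conjectured that at the catastrophe $\beta$ is described by the tritronquée solution, that is, the solution with $\Omega\sim-\sqrt{\xi/6}$ for $|\arg\xi|<4\pi/5$. From now on $\Omega$ denotes this solution. Costin, Huang and Tanveer [5] proved that it has no poles in $|\arg\xi|\le4\pi/5$, including $\xi=0$.

The closest rigorous result is that of Bertola and Tovbis [6]. They obtained the tritronquée asymptotics for NLS and discovered that the poles correspond to Peregrine breathers. Lu and Miller [7] proved an analogue for the sine-Gordon equation. In both works the solutions are defined by specially prepared scattering data, not by prescribed Cauchy data, and analyticity is essential. The sensitivity of the semiclassical limit to a loss of analyticity is discussed in [8].

Here we treat the Cauchy problem itself, with no analyticity assumption. Let
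$$K(s,0)=\sqrt{\nu\epsilon}\,A(\epsilon s),\qquad\tau(s,0)=\tau_0(\epsilon s),\tag{3}$$
where $A\ge0$ and $\tau_0$ are $C^\infty$ and satisfy the following condition.

**(H)** $A$ is supported in a compact interval $I$ on which $\tau_0'<0$. The minimum of $\tau_0'$ on $I$ is attained at a single point $x_*$, and $\tau_0'''(x_*)>0$, $A(x_*)>0$.

This condition is stable under $C^3$-small changes of $\tau_0$ and of $A$ on $I$. Put $\tau_*=\tau_0(x_*)$ and
$$n=\frac{\nu A(x_*)^2}{4|\tau_0'(x_*)|},\qquad \ell^4=\frac{32\,n\epsilon\,\tau_0'(x_*)^4}{\tau_0'''(x_*)},$$
$$X=\frac\ell n\Big(s-\frac{x_*}\epsilon-2\tau_*t\Big),\qquad T=\frac{\ell^2}n\Big(t-\frac1{2\epsilon|\tau_0'(x_*)|}\Big),\qquad\hat\beta=\frac{\beta+\tau_*}{\ell}.$$
In these variables (1) keeps its form, with the factor $n^{-2}$ in front of the last term. Thus $1/n$ is the dispersion parameter near the focus. **Throughout the paper**
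$$n_0\le n\le c\log(1/\epsilon).\tag{4}$$
The constants $n_0$, $c$ and those in the $O$-terms depend only on $A$, $\tau_0$ and the compact set named in each statement.

We prove three results. For $T<-4$, $\hat\beta$ is within $O(1/n)$ of an explicit solution of (2) that has an elliptic umbilic catastrophe at $(X,T)=(0,-4)$ (Theorem 1). Near that point
$$\hat\beta=i+i\Big(\frac94\Big)^{1/5}n^{-2/5}\,\Omega(\xi)+O(n^{-3/5}),\qquad \xi=\Big(\frac3{64}\Big)^{1/5}n^{4/5}\,(iX-T-4)\tag{5}$$
away from the poles of $\Omega$ (Theorem 2). At each pole the curvature forms a Peregrine spike of height $3\ell$ (Theorem 3). Formula (5) is the conjecture of [3], read with the scaling exponents of [4] and with all constants determined.

The price for allowing smooth Cauchy data is that the curvature is small. It starts at order $(n\epsilon)^{1/2}$ and is focused to order $(n\epsilon)^{1/4}$. We claim nothing for initial curvature of order one, which is the amplitude regime of [6].

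For bounded $n$, the focus is the nonlinear cusp caustic studied by Haberman and Sun [9] and by Kitaev [10]. Our tools are the Landau–Zener formula [11], nonlinear steepest descent [12, 13], and a Painlevé parametrix with frozen endpoints as in [6, 14]. The idea of removing a pole by a Schlesinger-type transformation comes from [6].

Section 2 describes the dispersionless solution. Section 3 computes the scattering data of (3), and Section 4 reduces the inverse problem to an analytic one. Sections 5, 6 and 7 prove the three theorems.

## 2. Dispersionless Da Rios system and its catastrophe

Write $\beta^0=a+ib$. The function
$$W=Xa+T\Big(a^2-\frac{b^2}2\Big)-\frac43\Big(a^4-3a^2b^2+\frac38b^4\Big)-2\log b$$
satisfies the Euler–Poisson–Darboux equation $W_{aa}+W_{bb}+W_b/b=0$. By the hodograph method [3], its nondegenerate critical points solve (2) in the variables $X,T$. They are given by
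$$T=8a^2-2(b^2+b^{-2}),\qquad X=4a(b^{-2}-b^2)-\tfrac{32}3a^3 .\tag{6}$$

Fix $T<-4$ and choose the root $b<1$. With $\varkappa=4a^2-T/2>2$ we have $X=4a\sqrt{\varkappa^2-4}-\frac{32}3a^3$, so
$$\frac{dX}{da}=4\sqrt{\varkappa^2-4}+32a^2\Big(\frac{\varkappa}{\sqrt{\varkappa^2-4}}-1\Big)\ge4\sqrt{T^2/4-4}>0 .$$
Hence (6) defines a smooth solution $\beta^0(X,T)$ on the whole half-plane $T<-4$. There
$$0<b<1,\qquad 2|a|b<1-b^2 .\tag{7}$$

At $T=-4$ the same computation leaves one singular point, $X=0$, where $\beta^0=i$ and $X\sim16a|a|$. At $(X,T)=(0,-4)$,
$$W=\mathrm{const}-\tfrac83\big[(b-1)^3-3a^2(b-1)\big]+O(|\beta^0-i|^4),$$
so the catastrophe is an elliptic umbilic.

## 3. Scattering data of the filament

We write $D$ for any quantity bounded by $Ce^{Cn}(\log\frac1\epsilon)^C$. By (4), each such quantity is smaller than any prescribed negative power of $\epsilon$ once $c$ is small and $n_0$ is large. The $\sigma_j$ are the Pauli matrices.

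Modify $\tau_0$ outside $I$ so that $\tau_0'$ is negative everywhere and constant for large $|x|$. This does not change $\psi(s,0)=\sqrt{\nu\epsilon}Ae^{iS_0/\epsilon}$, where $S_0'=\tau_0$. Define $x(\lambda)$ by $\tau_0(x(\lambda))=-\lambda$, and put
$$F(\lambda)=S_0(x(\lambda))+\lambda x(\lambda),\qquad\kappa(\lambda)=\frac{\nu A(x(\lambda))^2}{4|\tau_0'(x(\lambda))|}.$$
Consider the Zakharov–Shabat system
$$\Phi_s=\frac12\begin{pmatrix}-i\lambda&\psi\\-\bar\psi&i\lambda\end{pmatrix}\Phi .\tag{8}$$
If $e^{i\lambda s\sigma_3/2}\Phi$ is the identity to the left of the support of $\psi(s,0)$, let $(\mathsf a,\mathsf b)^T$ be its first column to the right of the support. The reflection coefficient is $r=\mathsf b/\mathsf a$.

**Lemma 1.** *The function $\mathsf a$ has no zeros in $\operatorname{Im}\lambda\ge0$, and for real $\lambda$*
$$r=r_0(\lambda)e^{-iF(\lambda)/\epsilon}+O\big(D\epsilon(1+|\lambda|)^{-3}\big).$$
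*Here $r_0$ is smooth, $1+|r_0|^2=e^{2\pi\kappa}$, and each derivative of $r_0$ is $O(D)$.*

*Proof.* Put $\eta=\sqrt\epsilon$ and $\Phi=e^{iS_0\sigma_3/2\epsilon}Y$. Then
$$\epsilon Y_x=\tfrac i2\big(-(\lambda+\tau_0)\sigma_3+\eta\sqrt\nu A\,\sigma_2\big)Y.\tag{9}$$
Let $\Lambda=1+2\max_I|\tau_0|$.

*The case $|\lambda|\le\Lambda$.* Introduce the increasing Morse variable $u$ by $S_0+\lambda x=F-u^2/2$. Equation (9) becomes
$$\epsilon Y_u=i\big(\tfrac u2\sigma_3+\eta g\sigma_2\big)Y,\qquad g=\frac{\sqrt\nu}2A\frac{dx}{du}.$$
The function $g$ is smooth in $(u,\lambda)$ and supported in a fixed interval $|u|<u_0$. Its value $g_0=g(0)$ satisfies $g_0^2=\kappa(\lambda)$.

The Landau–Zener system $Y_0'=i(\frac w2\sigma_3+g_0\sigma_2)Y_0$ is solved by parabolic cylinder functions [11]. It has a unitary solution with
$$Y_0(w)=e^{ig_0\sigma_1/w}e^{i(w^2/4+g_0^2\log|w|)\sigma_3}\big(C_\pm+O(Dw^{-2})\big),\qquad w\to\pm\infty,\tag{10}$$
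where $C_-$ is the identity and
$$C_+=\begin{pmatrix}e^{-\pi g_0^2}&-\bar b_0\\ b_0&e^{-\pi g_0^2}\end{pmatrix},\qquad b_0=-\frac{\sqrt{2\pi}\,e^{i\pi/4}g_0e^{-\pi g_0^2/2}}{\Gamma(1-ig_0^2)},\qquad|b_0|^2=1-e^{-2\pi g_0^2}.$$
The remainder in (10) is uniform in $g_0$. Indeed, after removing the first factor, the system has coefficient $i(w/2+g_0^2/w)\sigma_3$, plus a diagonal term $O(Dw^{-3})$, plus a smooth off-diagonal term $O(Dw^{-2})$. The last of these is integrated by parts once.

Define the smooth functions
$$\alpha=\frac{g-g_0}u,\qquad \pi_0=\frac{g^2-g_0^2}u,\qquad\tilde u=u+\frac{2\epsilon}u\int_0^u\pi_0 .$$
Both $e^{-i\eta\alpha\sigma_1}Y$ and $Y_0(\tilde u/\eta)$ solve systems $\epsilon\,\partial_u=iH$ of the form
$$H=\big(\tfrac u2+\epsilon\pi_0\big)\sigma_3+\eta g_0\sigma_2+\eta^3(\text{smooth off-diagonal term})+O(D\epsilon^2).$$
Therefore $Y=e^{i\eta\alpha\sigma_1}Y_0(\tilde u/\eta)\,\Xi$, where
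$$\Xi_u=\big(i\eta\,Y_0^{-1}\mathsf c\,Y_0+O(D\epsilon)\big)\Xi,\qquad \mathsf c=c_1\sigma_1+c_2\sigma_2,\qquad\|\mathsf c\|_{C^1}\le D .$$
The matrix $\mathsf C=(c_2\sigma_1-c_1\sigma_2)/u$ satisfies $-i[\frac u2\sigma_3,\mathsf C]=\mathsf c$. So for $|u|\ge\eta$,
$$Y_0^{-1}\mathsf c\,Y_0=\epsilon\,(Y_0^{-1}\mathsf C\,Y_0)_u+O(D\eta/|u|).$$
It follows that $\int_{-u_0}^{u_0}Y_0^{-1}\mathsf c\,Y_0\,du=O(D\eta)$. The Dyson series then shows that $\Xi(u_0)\Xi(-u_0)^{-1}$ is the identity up to $O(D\epsilon)$.

At $u=\pm u_0$ we have $\alpha=-g_0/u$, so $e^{i\eta\alpha\sigma_1}$ cancels the first factor of (10) up to $O(D\eta^3)$. Put $\varphi_\pm=\int_0^{\pm u_0}\pi_0\,du+g_0^2\log(u_0/\eta)$. Up to $O(D\epsilon)$, the scattering matrix is
$$e^{i(F/2\epsilon+\varphi_+)\sigma_3}\,C_+\,e^{-i(F/2\epsilon+\varphi_-)\sigma_3}.$$
This gives the formula for $r$, with $r_0=b_0e^{\pi\kappa-2i\varphi_+}$, and also
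$$\mathsf a=e^{-\pi\kappa+i\varphi}+O(D\epsilon),\qquad\varphi=\varphi_+-\varphi_-=-\frac\nu4\,\mathrm{p.v.}\!\int\frac{A^2\,dx}{\lambda+\tau_0}.\tag{11}$$

*The case $|\lambda|\ge\Lambda$.* Now $\kappa=0$ and $|\lambda+\tau_0|\ge|\lambda|/2$ on $I$. Diagonalize the coefficient matrix of (9) three times in succession, using unitary matrices equal to the identity outside $I$. Each step multiplies the off-diagonal part by $O(D\epsilon/|\lambda|)$. The diagonal part becomes
$$-\frac i2\Big(\lambda+\tau_0+\frac{\epsilon\nu A^2}{2(\lambda+\tau_0)}\Big)\sigma_3+O(D\epsilon^2).$$
Hence $\mathsf b=O(D\epsilon|\lambda|^{-3})$, and (11) holds again.

The exponent in (11) is continuous on $\mathbb R$ and vanishes at $\pm\infty$, and the error is much smaller than the main term. So $\mathsf a$ has no real zeros and its winding number is zero. Since $\mathsf a$ is analytic in the upper half-plane and tends to $1$ at infinity, it has no zeros there. ∎

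## 4. Reduction to an analytic problem

By Lemma 1 there are no solitons. The inverse scattering transform [15] therefore provides a matrix $M$, analytic off $\mathbb R$ and tending to the identity at infinity, with
$$M_+=M_-\begin{pmatrix}1+|\rho|^2&\bar\rho\\ \rho&1\end{pmatrix},\qquad\rho=re^{i(\lambda s+\lambda^2t)},$$
such that $Me^{-i\lambda s\sigma_3/2}$ solves (8). It has the symmetry $M(\lambda)=\sigma_2\overline{M(\bar\lambda)}\sigma_2$, which we call reflection.

Let $\lambda_0=-\tau_*$ and $\lambda=\lambda_0+\ell z$. Expand $M_{12}/M_{22}=m_1/z+m_2/z^2+o(z^{-2})$ as $z\to i\infty$. Inserting the expansion of $M$ into (8) gives $\psi=2i\ell m_1$ and $i\psi_s/\psi=\lambda_0+\ell m_2/m_1$. Hence
$$K=2\ell|m_1|,\qquad\hat\beta=\mathcal B[M]:=\operatorname{Re}(m_2/m_1)+2i|m_1| .\tag{12}$$
The quantity $\mathcal B$ is unchanged by right multiplication by diagonal matrices, and by left multiplication by constant unitary diagonal matrices.

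We have $F'=x(\lambda)$. By (H), the function $F''=1/|\tau_0'|$ has its unique minimum on $-\tau_0(I)$ at $\lambda_0$, and $F''''(\lambda_0)=\tau_0'''(x_*)/\tau_0'(x_*)^4$. For bounded $X,T$ and $\lambda\in-\tau_0(I)$, the definitions of $\ell,X,T$ therefore give
$$\lambda s+\lambda^2t-F/\epsilon=\mathrm{const}+nV_\epsilon(z),$$
$$V_\epsilon=V+O(\ell|z|^5),\qquad V=Xz+Tz^2-\tfrac43z^4 .$$
For $|z|$ larger than a constant, in the same range of $\lambda$,
$$-\operatorname{sgn}(z)\,V_\epsilon'\ge C^{-1}|z|^3,\qquad|V_\epsilon^{(j)}|\le C_j|z|^3\quad(j\ge1).\tag{13}$$
The same bounds hold for $V$.

Call a function on a contour *negligible* if its product with $1+|z|$ has norm $O(D\ell^{1/5})$ in $L^1\cap L^\infty$. By (4) this norm is $O(\epsilon^{1/40})$, which is smaller than any power of $1/n$.

Fix $a+ib$ in a compact subset of the upper half-plane. Divide that half-plane into
$$\Pi_t=\{\operatorname{Im}z>b\},\qquad\Pi_{r},\Pi_l=\{0<\operatorname{Im}z<b,\ \operatorname{Re}z\gtrless a\}.$$
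Subscripts $t,r,l$ denote boundary values from these regions. Set
$$U(f)=\begin{pmatrix}1&f\\0&1\end{pmatrix},\quad L(f)=\begin{pmatrix}1&0\\f&1\end{pmatrix},\quad\Theta=V-2\log\frac{z-a}i,\quad q=\sqrt{1-e^{-2\pi n}} .$$

**Lemma 2.** *There is a bounded, reflection-symmetric matrix $N(z)$, tending to the identity at infinity and analytic in the three regions and their mirror images, such that $\mathcal B[N]=\mathcal B[M]$. Up to negligible terms, $N$ has no jump on $\mathbb R$ and*
$$N_t=N_rU(qe^{-in\Theta}),\qquad N_t=N_lL(qe^{in\Theta}),\qquad N_l=N_r\begin{pmatrix}e^{-2\pi n}&qe^{-in\Theta}\\-qe^{in\Theta}&1\end{pmatrix}.$$

*Proof.* By Lemma 1, $\rho$ equals $\rho_0=r_0e^{inV_\epsilon}$ up to a constant phase and a negligible term. Let $Z=\ell^{-1/10}$. Let $\chi$ be a smooth cutoff equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Define
$$\tilde\kappa=\kappa+\chi\Big(\frac z{4Z}\Big)(n-\kappa),\qquad\delta(z)=\exp\Big(-i\int_a^\infty\frac{\tilde\kappa(\mu)\,d\mu}{\mu-z}\Big).$$
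Then $\delta^{\pm1}=O(D)$. Since $\kappa(\lambda_0)=n$, the difference $1+|\rho_0|^2-e^{2\pi\tilde\kappa}$ is negligible. For $|z|\le2Z$,
$$\frac d{dz}\log\frac{\delta}{(a-z)^{in}}=-i\int_{4Z}^\infty\frac{\tilde\kappa-n}{(\mu-z)^2}\,d\mu=O(D\ell),$$
because $|\tilde\kappa-n|\le Cn\min(\ell\mu,1)$. So on this disc $\delta$ equals $(a-z)^{in}$ times a constant phase times $1+O(D\ell Z)$.

Up to negligible terms, the jump of $M\delta^{-\sigma_3}$ is
$$L(\bar f_r)U(f_r)\ \ (z>a),\qquad U(\bar f_l)L(f_l)\ \ (z<a),$$
where $f_r=\bar\rho_0\delta_+\delta_-$ and $f_l=\rho_0\delta^{-2}$. We have $|r_0(\lambda_0)|=qe^{\pi n}$. After conjugation by a constant unitary diagonal matrix we therefore get, for $|z|\le2Z$,
$$f_r=qe^{-in\Theta}+O(D\ell Z^5),\qquad f_l=qe^{in\Theta}+O(D\ell Z^5).\tag{14}$$

We now approximate $f_r$ by a function analytic in $\Pi_r$. Put $f^0=qe^{-in\Theta-\ell(z-a)}$. On $z>a$ put $\Delta=(1-\chi(z/Z))(f_r-f^0)$, and define
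$$\Delta^\sharp(z)=\frac{(z+i)^{-3}}{2\pi i}\int_Z^\infty\frac{(\mu+i)^3\Delta(\mu)}{\mu-z}\,d\mu,\qquad\tilde f_r=f^0+\Delta^\sharp .$$
The function $\Delta$ is a sum of two terms, with phases $-nV_\epsilon$ and $-nV$. Their amplitudes are compactly supported or exponentially decaying, and each of their derivatives is $O(D)$. By (13), four integrations by parts give
$$\Big|\int(\mu+i)^3\Delta(\mu)e^{i\varpi\mu}d\mu\Big|\le DZ^{-2}(1+\varpi)^{-2},\qquad\varpi\ge0 .$$
For $\operatorname{Im}z<0$ we have $(\mu-z)^{-1}=-i\int_0^\infty e^{i\varpi(\mu-z)}d\varpi$. So the lower boundary value satisfies $\Delta^\sharp_-=O(DZ^{-2}|z+i|^{-3})$. The top and left sides of $\Pi_r$ lie at distance at least $b$ from the support of $\Delta$, and direct integration by parts gives the same bound for $\Delta^\sharp$ there.

On the real axis,
$$f_r-\tilde f_r=\chi(z/Z)(f_r-f^0)-\Delta_-^\sharp,$$
which is negligible by (14). On the other two sides $\tilde f_r-qe^{-in\Theta}$ is negligible, because $e^{-in\Theta}=O(De^{-|z|^3/C})$ there. The same construction, starting from $qe^{in\Theta+\ell(z-a)}$, gives $\tilde f_l$ in $\Pi_l$.

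In $\Pi_t$, $\Pi_r$ and $\Pi_l$ respectively, define $N$ as $M\delta^{-\sigma_3}$, $M\delta^{-\sigma_3}U(-\tilde f_r)$ and $M\delta^{-\sigma_3}L(-\tilde f_l)$. Extend it by reflection. The stated jumps follow, using $1-q^2=e^{-2\pi n}$. ∎

## 5. Motion before the catastrophe

Take $a+ib=\beta^0(X,T)$. Put $w=z-a$ and $R=\sqrt{w^2+b^2}\sim z$, with the cut on the vertical segment $[\bar\beta^0,\beta^0]$. In the cut upper half-plane define
$$h(z)=-\frac{16}3\int_{\beta^0}^z(w^2+3aw+p)R\,dz,\qquad p=\frac{b^2}4+\frac3{4b^2}.\tag{15}$$
Equations (6) say exactly that $h'=V'-2/w+O(w^{-2})$. On the segment $h_l=-h_r$, and since $p\ge b^2$,
$$\operatorname{Im}h_r(a+iv)=\frac{16}3\int_v^b(p-u^2)\sqrt{b^2-u^2}\,du\in(0,\pi],\qquad0\le v<b,\tag{16}$$
with the value $\pi$ at $v=0$.

It follows that $\operatorname{Im}h=\operatorname{Im}\Theta=\pm\pi$ for real $z\gtrless a$. So $G=h-\Theta$ extends by reflection to a function analytic off the segment. Its imaginary part is bounded and $G(\infty)$ is real. The matrix
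$$S=e^{-inG(\infty)\sigma_3/2}\,N\,e^{inG\sigma_3/2}$$
has $\mathcal B[S]=\hat\beta$. Up to negligible terms its jumps are
$$S_t=S_rU(qe^{-inh}),\qquad S_t=S_lL(qe^{inh}),\qquad S_l=S_r\begin{pmatrix}e^{-2\pi n-inh_r}&q\\-q&e^{inh_r}\end{pmatrix}.\tag{17}$$

We next find the sign of $\operatorname{Im}h$ on the horizontal rays. For $w=ib+u$, $u>0$, we have $\operatorname{Im}R>0$ and
$$\frac{\operatorname{Re}R}{\operatorname{Im}R}=\frac{u+\varrho}b,\qquad\varrho=\tfrac12\big(\sqrt{u^2+4b^2}-u\big)\in(0,b].$$
Therefore
$$-\frac3{16}\,\frac{\operatorname{Im}h'}{\operatorname{Im}R}=3(u+a)^2+(p-b^2-3a^2)+\varrho\,(2u+3a).\tag{18}$$
By (7), $p-b^2-3a^2>\frac32(1-b^2)>3|a|b$, so (18) is positive for $u\ge0$. Hence $\operatorname{Im}h<0$ on the right ray, and it tends to $-\infty$ cubically. The symmetry $(w,a)\to(-\bar w,-a)$ gives $\operatorname{Im}h>0$ on the left ray. These signs and (16) also hold at the catastrophe, where $a=0$ and $b=p=1$.

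Remove small fixed discs around $\beta^0$ and $\bar\beta^0$. Outside them, up to negligible and exponentially small terms, the only jump of $S$ is $S_l=S_r\,i\sigma_2$ on the segment. We use the following standard consequence three times.

**Matching principle.** Suppose that $P^{\rm out}$ and $P$ are matrices with these properties.

- $P^{\rm out}$ is reflection-symmetric, tends to the identity at infinity, and is bounded together with its inverse outside the discs. Its only jump there is $i\sigma_2$ on the segment.
- $P$ is defined in the upper disc and has the jumps (17), with $q$ replaced by $1$ and $e^{-2\pi n}$ by $0$. Both $P$ and $P^{-1}$ are bounded by a power of $n$.
- On the boundary circle, $P=P^{\rm out}(1+O(\vartheta))$, where $1/n\le\vartheta\ll1$.

Then the coefficients $m_1,m_2$ of $S$ and of $P^{\rm out}$ differ by $O(\vartheta)$.

To see this, let $E=S(P^{\rm out})^{-1}$ outside the discs, $E=SP^{-1}$ in the upper disc, and extend by reflection. The jump of $E$ is $1+w_E$ with $\|(1+|z|)w_E\|_{L^1\cap L^\infty}=O(\vartheta)$. By the $L^2$ small-norm theory [12, 13], the coefficients of $z^{-1}$ and $z^{-2}$ in $E$ are $O(\vartheta)$.

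For $T<-4$ take
$$P^{\rm out}=\gamma^{\sigma_2},\qquad\gamma=\Big(\frac{z-\beta^0}{z-\bar\beta^0}\Big)^{1/4},\qquad\gamma_l=i\gamma_r .$$
Here $P^{\rm out}_{12}/P^{\rm out}_{22}=-b/(2w)+O(w^{-3})$, so $\mathcal B[P^{\rm out}]=\beta^0$.

Since $b<1$, the function $h$ vanishes exactly like $(z-\beta^0)^{3/2}$. By (16) and (18), the three arcs leaving $\beta^0$ lie strictly inside three consecutive sectors in which $\operatorname{Im}h$ has constant sign. The usual Airy parametrix [13] therefore provides $P$ with $\vartheta=1/n$. We have proved the following.

**Theorem 1.** *Assume (3), (H) and (4). Uniformly on compact subsets of the half-plane $T<-4$,*
$$\hat\beta=\beta^0(X,T)+O(1/n),$$
*where $\beta^0$ is the solution (6) of the dispersionless Da Rios system.*

## 6. Double scaling limit and the Painlevé-I equation

We use the Lax pair of Painlevé-I in the form given by Kapaev [16, §2]; see also [17]. His variable $x$ is our $-\xi$. By Theorem 2.2 and formula (2.16b) of [16], the tritronquée solution has Stokes multipliers $s_{\pm2}=0$ and $s_0=s_{\pm1}=i$.

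Multiply his canonical solutions $\Psi_1$, $\Psi_2=\Psi_3=\Psi_4$ and $\Psi_5$ on the right by $D_0=\operatorname{diag}(1,-i)$, and on the left by $D_0^{-1}(\sigma_3+\sigma_1)/\sqrt2$. This gives matrices $\Psi_r,\Psi_t,\Psi_l$ of determinant one. They are entire in $\zeta$, analytic in $\xi$ away from the poles of $\Omega$, and related by
$$\Psi_t=\Psi_rU(1)=\Psi_lL(1).$$
In the sectors $(-\frac\pi5,\frac{3\pi}5)$, $(\frac\pi5,\frac{9\pi}5)$ and $(\frac{7\pi}5,\frac{11\pi}5)$ of $\arg\zeta$, respectively, they satisfy
$$\Psi=\zeta^{\sigma_2/4}\Big(1-\frac{\mathcal H\sigma_3}{\zeta^{1/2}}+\frac{\mathcal H^2+\Omega\sigma_2}{2\zeta}+O(\zeta^{-3/2})\Big)e^{\theta\sigma_3},\tag{19}$$
$$\theta=\tfrac45\zeta^{5/2}-\xi\zeta^{1/2},\qquad\mathcal H=\tfrac12\Omega_\xi^2-2\Omega^3+\xi\Omega .$$
The expansion is uniform on closed subsectors and for $\xi$ in compact sets without poles. Also $\mathcal H_\xi=\Omega$, and the row $\phi=(1,i)\Psi$ satisfies
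$$\phi_{\xi\xi}=(\zeta+2\Omega)\phi,\qquad-\phi_\xi=(1,-i)\Psi .\tag{20}$$

Let $\xi$, defined in (5), be bounded. Freeze the endpoint at $a+ib=i$, so that $R=\sqrt{z^2+1}$ and $\gamma=((z-i)/(z+i))^{1/4}$. Replace (15) by
$$h=h_c+\big(X+(T+4)z\big)R,\qquad h_c=-\frac{16}3\int_i^zR^3dz .$$
The added term is real on $\mathbb R$, changes sign across the segment, and is $O(n^{-4/5}(1+|z|^2))$. So $G=h-\Theta$ has the same properties as before, and (17) and the matching principle remain valid.

**The local variable.** Define $k_0$ near $z=i$ by $\frac45k_0^5=-\frac i2h_c$, taking it positive on the right side of the segment. Then $k_0^2$ is a conformal coordinate, with
$$k_0^2=ic_*(z-i)+\dots,\qquad R=(2/c_*)^{1/2}k_0+\dots,\qquad c_*=(128/9)^{1/5}.$$
Since $(2c_*)^{-1/2}=(3/64)^{1/5}$, the function $-\frac i2h$ is odd and analytic in $k_0$, with linear coefficient $-n^{-4/5}\xi$.

Consider the map $(f,e_1,e_3)\mapsto\frac45f^5+e_3f^3+e_1f$, where $f$ is an odd bounded analytic function of $k_0$ on a disc. Its derivative at $(k_0,0,0)$ is $4k_0^4\,\delta f+k_0^3\,\delta e_3+k_0\,\delta e_1$, which is invertible. By the inverse function theorem, the map takes the value $-\frac i2h$ at some $f=k_0+O(n^{-4/5})$ and $e_j=O(n^{-4/5})$. Put
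$$k=n^{1/5}f,\qquad\zeta=k^2+\tfrac12n^{2/5}e_3,\qquad\xi'=n^{4/5}\big(\tfrac38e_3^2-e_1\big)=\xi+O(n^{-4/5}).$$
Expanding $\theta(\zeta,\xi')$ in $k$ shows that $\theta+\frac i2nh=O(n^{-2/5}/k)$ for $|k|\ge1$. On the boundary circle $|k|\asymp n^{1/5}$, so there
$$\theta=-\tfrac i2nh+O(n^{-3/5}),\qquad\zeta^{1/2}=k\,(1+O(n^{-4/5})).\tag{21}$$

In the three parts of the disc take $\Psi=\Psi_r,\Psi_t,\Psi_l$, evaluated at $(\zeta,\xi')$. If the disc is small, these parts are mapped into the sectors of (19) for large $\zeta$. The matrix $\Psi e^{inh\sigma_3/2}$ has the jumps required of $P$ and is polynomially bounded.

**Matching.** Suppose that $\xi$ stays away from the poles. By (19) and (21), on the circle
$$\Psi e^{inh\sigma_3/2}=k^{\sigma_2/2}\,e^{\Omega\sigma_2/2k^2}\,e^{-\mathcal H\sigma_3/k}\,\big(1+O(n^{-3/5})\big).\tag{22}$$
We absorb the last two exponentials into the outer solution.

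For the last one, choose real $\alpha_0,\alpha_1=O(n^{-1/5})$ so that, with $\mathsf g=i(\alpha_0+\alpha_1z)/R$, the sum $\mathsf g+\mathcal H/k$ vanishes at $z=i$. For the other, move the endpoint to
$$\tilde\beta=i-\frac{2\Omega(\xi')}{(k^2)'(i)}=i+\frac{2i}{c_*}n^{-2/5}\Omega(\xi)+O(n^{-6/5}).$$
Outside the discs let $\tilde\gamma=\big((z-\tilde\beta)/(z-\overline{\tilde\beta})\big)^{1/4}$, with the same cut as $\gamma$. By the choice of $\tilde\beta$, the function
$$v=-\frac{\tilde\beta-i}{4(z-i)}-\frac\Omega{2k^2}-\frac14\log\frac{z-\overline{\tilde\beta}}{z+i}$$
is analytic in the disc. On the circle, $\log(\tilde\gamma/\gamma)=v+\Omega/2k^2+O(n^{-4/5})$. Define
$$P^{\rm out}=e^{-\mathsf g(\infty)\sigma_3}\,\tilde\gamma^{\sigma_2}e^{\mathsf g\sigma_3},$$
$$P=e^{-\mathsf g(\infty)\sigma_3}\,e^{v\sigma_2}\Big[\gamma^{\sigma_2}e^{(\mathsf g+\mathcal H/k)\sigma_3}k^{-\sigma_2/2}\Big]\Psi e^{inh\sigma_3/2}.$$

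Across the segment $\mathsf g$ and $k$ change sign, and $i\sigma_2$ anticommutes with $\sigma_3$. So $P^{\rm out}$ has the jump $i\sigma_2$ and the bracket has no jump. The bracket is bounded at $z=i$, because $\mathsf g+\mathcal H/k=O(|z-i|^{1/2})$. Hence it is analytic in the disc.

Now insert (22) into $P$. Commuting a factor $1+O(n^{-1/5})$ with a factor $1+O(n^{-2/5})$ costs $O(n^{-3/5})$, so $P=P^{\rm out}(1+O(n^{-3/5}))$ on the circle. Since $\mathsf g(\infty)$ is imaginary, $\mathcal B[P^{\rm out}]=\tilde\beta$. Finally $2/c_*=(9/4)^{1/5}$, and the matching principle gives (5).

**Theorem 2.** *Assume (3), (H) and (4). Uniformly for $\xi$ in any compact set containing no pole of the tritronquée solution $\Omega$,*
$$K=\ell\Big[1+\big(\tfrac94\big)^{1/5}n^{-2/5}\operatorname{Re}\Omega(\xi)+O(n^{-3/5})\Big],$$
$$\tau=\tau_*+\ell\Big[\big(\tfrac94\big)^{1/5}n^{-2/5}\operatorname{Im}\Omega(\xi)+O(n^{-3/5})\Big].$$

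By [5], the theorem covers every compact subset of $\operatorname{Re}\xi\ge0$. This includes the catastrophe time $T=-4$, at which the conjecture of [3] is formulated.

## 7. Flutter of the filament

Let $\xi_p$ be a pole of $\Omega$ and let $(X_p,T_p)$ be the corresponding point. Suppose that
$$\omega=n(X-X_p)+in(T-T_p)$$
is bounded. We keep $h,k,\zeta,\xi'$ from Section 6 and put $d=\xi_p-\xi'=O(n^{-1/5})$.

Near the pole, $\Omega=d^{-2}+O(d^2)$ and $d\mathcal H=1+O(d)$. Every solution of the equation in (20) therefore has the form
$$\phi=C_1\big(d^{-1}-\tfrac12\zeta d\big)+C_2d^2+O(d^3).$$
Consequently the two rows
$$\phi_1=d^{-1}\phi_d+(d^{-2}+\zeta)\phi,\qquad\phi_2=-d\,\phi$$
are analytic at $d=0$. They form a matrix $\hat\Psi$ that is entire in $\zeta$, has constant nonzero determinant, and has the same jumps as $\Psi$.

On a small fixed circle $|d|=\mathrm{const}$, formulas (19) and (20) give
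$$\phi_1e^{-\theta\sigma_3}=\zeta^{3/4}\big[(1,i)+O(\zeta^{-1/2})\big],$$
$$\phi_2e^{-\theta\sigma_3}=\zeta^{-3/4}\big[d\mathcal H\,(1,-i)-d\,\zeta^{1/2}(1,i)+O(\zeta^{-1/2})\big].$$
All the explicit terms are analytic in $d$ inside that circle, so by the maximum principle the estimates hold inside it as well. Combining them with (21), we get on the boundary of the $z$-disc
$$\hat\Psi e^{inh\sigma_3/2}=Q\,\big(1+O(n^{-1/5})\big),\qquad Q=\begin{pmatrix}k^{3/2}(1,i)\\ k^{-3/2}(1,-i)-d\,k^{-1/2}(1,i)\end{pmatrix}.\tag{23}$$
Here we used that $k^{-3\sigma_3/2}Q$ is bounded on that boundary and has constant nonzero determinant.

The ratio $k/\gamma^2$ is analytic in the disc. At $z=i$ it equals $in^{1/5}\sqrt{2c_*}\,(1+O(n^{-4/5}))$. Hence
$$\omega':=d\,(k/\gamma^2)\big|_{z=i}=\omega+O(n^{-3/5}).$$
Consider the rows
$$\mathsf e_1=\gamma^{-3}(1,-i)-\omega'\gamma^{-1}(1,i),\qquad\mathsf e_2=\gamma^3(1,i)+\bar\omega'\gamma\,(1,-i).$$
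Both have the jump $i\sigma_2$, and reflection interchanges them up to sign. Their determinant is the constant $2i(1+|\omega'|^2)$.

Each of them is a combination of the rows $Q_1,Q_2$ of $Q$ with coefficients analytic in the disc. For $\mathsf e_2$ this is immediate. For $\mathsf e_1$ it follows from
$$\mathsf e_1-(k^{1/2}/\gamma)^3Q_2=\gamma^{-1}\big(dk/\gamma^2-\omega'\big)(1,i)$$
and the definition of $\omega'$.

Let $P^{\rm out}$ be the matrix whose rows are constant combinations of $\mathsf e_1,\mathsf e_2$ and which tends to the identity at infinity. Then $P^{\rm out}Q^{-1}$ is analytic in the disc. By (23), the matrix $P=P^{\rm out}Q^{-1}\hat\Psi e^{inh\sigma_3/2}$ satisfies the matching principle with $\vartheta=n^{-1/5}$.

The first row of $P^{\rm out}$ is
$$\frac{(1-\bar\omega')\,\mathsf e_1+(1+\omega')\,\mathsf e_2}{2(1+|\omega'|^2)} .$$
Since $\gamma=1-i/(2z)+\dots$, its coefficient $m_1$ is
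$$m_1=\frac{3-|\omega'|^2+4i\operatorname{Im}\omega'}{2(1+|\omega'|^2)} .$$
Formula (12) now gives the last result.

**Theorem 3.** *Assume (3), (H) and (4). For every pole $\xi_p$ of $\Omega$, uniformly for $\omega$ in compact sets,*
$$K=\ell\,\Big|1-\frac{4(1+i\operatorname{Im}\omega)}{1+|\omega|^2}\Big|+O(\ell n^{-1/5}).$$

This is the modulus of the Peregrine breather [18]. The curvature rises to $3\ell$ at $\omega=0$ and falls to $O(\ell n^{-1/5})$ at $\omega=\pm\sqrt3$, over an arclength of order $1/\ell$.

Thus at the catastrophe time itself the curvature near the umbilic point differs from $\ell$ only by $O(\ell n^{-2/5})$. Flutter sets in after a delay of order $n^{-4/5}$ in $T$. By [5], the centres of these spikes lie in the wedge $|X|<(T+4)\tan(\pi/5)$.

The upper bound in (4) comes from the factors $e^{Cn}$ in Sections 3 and 4. We do not know whether it is optimal for $C^\infty$ data.
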